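# The price of locality in verifying arbitrary pure states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-qubit states and stabilizer states can be verified by local measurements using only a constant factor more copies than an unrestricted verifier needs. We show that for general pure states of $N$ parties the worst-case factor is polynomial, lying between $c\sqrt N$ and $2N-2$. The upper bound holds for all local dimensions, where the previous dimension-independent bound was $2^{N-1}$. The lower bound holds already for qubits, against arbitrary adaptive single-qubit operations with unlimited classical communication. We also show that a local verifier who must accept slightly imperfect states can need $\exp(cN^{1/3})$ copies, even to tell fidelity $99\%$ from fidelity $10\%$.

---

The quickest way to check that a device prepares a state $|\psi\rangle$ is to project its output onto $|\psi\rangle$. About $\epsilon^{-1}\ln\delta^{-1}$ copies then rule out infidelity $\epsilon$ with confidence $1-\delta$. This measurement can be as difficult as the preparation itself, so one would rather measure the subsystems separately. Pallister, Linden and Montanaro [1] found the optimal non-adaptive projective strategy for two qubits, and showed that locality costs only a constant factor for these states and for stabilizer states.

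That conclusion has since been extended widely. Communication improves the two-qubit constant [2] and gives a factor of at most $2$ for all bipartite states [3,4]. For entangled stabilizer states of qubits the optimal factor is $3/2$ [5,6]. Following Huang, Preskill and Soleimanifar [7], almost all states are now known to be certifiable from a number of copies independent of their size [8–10].

Less is known about the worst case. For $N$ parties of arbitrary dimension, Li and Zhu proved a factor of $2^{N-1}$ [11]. For $N$ qubits, Gupta, He and O'Donnell proved a factor of $N$ [12]. They asked whether single-qubit measurements obey any lower bound stronger than order $\epsilon^{-1}$, and whether a comparably efficient test can tolerate a constant fraction of the rejected infidelity. The lower bounds known to us that grow with $N$ restrict either the adaptivity [10,12] or the measurement axes [13].

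Here we show that the constant-factor conclusion of [1] fails for general states, however adaptive the verifier, and that a linear factor holds in its place for every pure state in every dimension. We answer the first question of [12] affirmatively and the second negatively.

***Premise.***— In the framework of [1], each copy undergoes a randomly chosen test that $|\psi\rangle$ always passes. The average "pass" operator $\Omega$ is called a *strategy*. If

$$\mathbb 1-\Omega\ \ge\ \nu\,(\mathbb 1-|\psi\rangle\langle\psi|),$$

then a state of fidelity at most $1-\epsilon$ fails with probability at least $\nu\epsilon$. Hence $n=\lceil\nu^{-1}\epsilon^{-1}\ln\delta^{-1}\rceil$ copies suffice. Let $\nu(\psi)$ be the supremum of $\nu$ over strategies built from local operations and classical communication on one copy. Then $1/\nu(\psi)$ is the price of locality.

Our lower bounds cover a larger class, which we call *local protocols*. Every qubit of every copy is treated as a separate party, and the verifier is allowed:

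1. *General measurements.* Any instrument may be applied to a qubit and its private ancillas, including weak and repeated measurements.
2. *Full adaptivity.* The next qubit and instrument may depend on all earlier outcomes, from any copy.
3. *Any decision rule.* The target need not be accepted with certainty.

Throughout, $c,C,c_1,C_0,\dots$ are positive absolute constants.

***Arbitrary pure states.***— A single known error is easy to detect, because two orthogonal pure states can always be distinguished perfectly by local measurements [14]. The protocol of [12] splits the infidelity into a telescoping sum with one term per qubit. Given the preceding outcomes, each term involves one error. For a party of dimension $d$ there are $d-1$ errors instead. We handle them together by a filter that leaves only two levels, with equal amplitudes.

**Theorem 1.** *Every pure state of $N\ge2$ parties, of any finite dimensions, has a strategy with $\nu\ge 1/(2N-2)$ in which each party measures once, in a prescribed order. Thus $\lceil(2N-2)\epsilon^{-1}\ln\delta^{-1}\rceil$ copies suffice.*

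All proofs are in the Supplemental Material. Theorem 1 matches the bound of [11] for $N=2,3$ and improves on it exponentially as $N$ grows, at the cost of using non-projective measurements. For qubits, [12] has the better constant.

***States that resist local verification.***— Our main result is that polynomial growth is unavoidable.

**Theorem 2.** *For every sufficiently large $N$ there is an $N$-qubit state $|\psi\rangle$ with the following property. Let $0<\epsilon\le\frac14$ and $0<\delta\le\frac13$. Any local protocol that accepts $|\psi\rangle$, and rejects every state of fidelity at most $1-\epsilon$, each with probability at least $1-\delta$, uses*

$$n\ \ge\ c\sqrt N\,\epsilon^{-1}\ln\delta^{-1}$$

*copies.*

Together, the two theorems give, for large $N$,

$$c\sqrt N\ \le\ \sup_\psi\,\frac1{\nu(\psi)}\ \le\ 2N-2 .$$

The idea is to force the verifier to learn something that destroys the coherence being tested. As in the non-adaptive lower bound of [12], the target is essentially a superposition of random product states. The new ingredient is that each branch carries a hidden label $z\in\mathbb R^m$, with $m\approx\sqrt N$, which biases all three Bloch components of every qubit. The error is a random phase $e^{\mathrm i s\cdot z}$ on each branch. Detecting it requires interference between branches whose labels are at squared distance of order $m$.

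Whichever axis is measured, a qubit reveals a little about $z$. The verifier can choose axes that avoid a few directions in $\mathbb R^m$, but only a constant number of them. We halt the protocol part-way, a device that goes back to [15]. At that point the branches have not yet interfered, and the total variance of $z$ has fallen from order $m$ to order $1$. Even a global measurement can then detect only a fraction $O(1/m)$ of the error.

***Imperfect preparation.***— In practice a verifier should also accept states that are merely very good. Call a protocol *$\eta$-tolerant* if it accepts states of infidelity at most $\eta\epsilon$ and rejects states of infidelity at least $\epsilon$, each with probability at least $2/3$. The protocol of [12] achieves $\eta=1/(2N)$ for all qubit targets with $O(N/\epsilon)$ copies. For typical targets, constant $\eta$ is achievable at a cost independent of $N$ [8–10]. The worst case is very different.

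**Theorem 3.** *Let $N$ be sufficiently large and $C/\sqrt N\le\eta<1$. There is an $N$-qubit target for which, for all $0<\epsilon\le\frac9{10}$, any $\eta$-tolerant local protocol uses*

$$n\ \ge\ \epsilon^{-1}\exp\!\big[c\,(\eta^2N)^{1/3}\big]$$

*copies.*

At fixed $\epsilon$, polynomially many copies therefore permit only $\eta=O(N^{-1/2}\ln^{3/2}N)$. Taking $\epsilon=0.9$ and $\eta=1/90$ shows that estimating the fidelity with a known pure state, even to within $\pm0.4$, can require $\exp(cN^{1/3})$ copies.

We have not determined the exact growth of the worst-case price between $\sqrt N$ and $N$. Our hard states come from a probabilistic argument with unoptimised constants, so Theorems 2 and 3 are asymptotic statements. They do not cover joint measurements on qubits from different copies.

---

# Supplemental Material

Appendix A formalises local protocols, and Appendix B proves Theorem 1. Appendix C constructs the hard states. Appendices D and E use them to prove Theorems 2 and 3. We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Frobenius norms. Outside Appendix B, $N$ is sufficiently large.

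## Appendix A: Local protocols

A local protocol is a finite tree. At each node an instrument acts on one qubit and its ancillas, and the outcome selects a child. A coin toss is an instrument whose Kraus operators are multiples of the identity. We may assume one Kraus operator per outcome, since the verifier can ignore the extra information. We delete nodes that no input can reach. Our bounds do not depend on the size of the tree, so they also hold for limits of such protocols.

**Lemma 4.** *On input $\sigma_1\otimes\dots\otimes\sigma_n$, a leaf $y$ has probability $\prod_j\operatorname{tr}(F^{(j)}_y\sigma_j)$, where the operators $F_y^{(j)}\ge0$ do not depend on the input. If all copies but the $j$th are in fixed states, the distribution of $y$ is produced by a single-copy local protocol on $\sigma_j$.*

*Proof.* The accumulated Kraus operator at any node is a tensor product over copies, which gives the product formula at every node. The conditional outcome probabilities of a step on copy $l\neq j$ are ratios of $l$th factors. They do not depend on $\sigma_j$, so that step can be replaced by a coin toss. ∎

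For $h=(h_1,\dots,h_N)$ with $h_i\in\mathbb R^3$ and $|h_i|\le1$, define

$$E(h)=\bigotimes_{i=1}^N(\mathbb 1+h_i\cdot\vec\sigma),\qquad |h|^2=\sum_i|h_i|^2,$$

where $\vec\sigma=(X,Y,Z)$. Call $h$ *intermediate* if $N/10^4\le|h|^2\le N/5000$.

**Lemma 5.** *Any single-copy local protocol can be implemented by an instrument $\{K_x\}$ followed by a measurement depending on $x$, such that*

$$K_x^\dagger K_x=q_xE(h_x),\qquad\sum_xq_xE(h_x)=\mathbb 1. \tag{S1}$$

*Here $(q_x)$ is a probability distribution and every $h_x$ is intermediate.*

*Proof.* Extend each leaf by a complete rank-one measurement of every party. At any node the accumulated Kraus operator $K$ is a tensor product, so $K^\dagger K=qE(h)$ for some $q>0$ and $h$.

We have $|h|^2=0$ at the root and $|h|^2=N$ at the new leaves. A step changes only one $h_i$, so it changes $|h|^2$ by at most $1$. Stop each path at its first node with $|h|^2\ge N/10^4$. These nodes are intermediate and form a complete instrument. The trace of the completeness relation gives $\sum_xq_x=1$. The original outcome is obtained by running whatever remains of the original protocol. ∎

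## Appendix B: A strategy for every pure state

We use two known results.

* Two orthogonal multipartite pure states can be distinguished perfectly with each party measuring once, in any prescribed order, and announcing the outcome [14].
* Every bipartite pure state has a strategy with one-way communication and $\nu\ge1/2$ [3,4].

**Theorem 1 (restated).** *Every pure state of $N\ge2$ parties has a strategy with $\nu\ge1/(2N-2)$ in which each party measures once, in a prescribed order.*

*Proof.* Fix a basis for each party. For a string $x$ of outcomes of the first $k$ parties, let $|\psi_x\rangle$ be the normalised conditional target state of the rest. Put

$$\Pi_k=\sum_{x}|x\rangle\langle x|\otimes|\psi_x\rangle\langle\psi_x|,$$

summing over strings of length $k$ that have nonzero probability in $|\psi\rangle$. In particular $\Pi_0=|\psi\rangle\langle\psi|$.

We define tests $k=1,\dots,N-1$, with "fail" operators $F_k$. In test $k$, the first $k-1$ parties measure in their bases and obtain $x$. The test fails if $x$ is impossible for $|\psi\rangle$.

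In test $N-1$, the last two parties then apply the bipartite strategy for $|\psi_x\rangle$. Hence $F_{N-1}\ge\frac12(\mathbb 1-\Pi_{N-2})$.

For $k\le N-2$, write $|\psi_x\rangle=\sum_i\sqrt{p_i}\,|a_i\rangle$, where $|a_i\rangle=|i\rangle|\psi_{xi}\rangle$ and all $p_i>0$. Party $k$ applies the instrument with Kraus operators

$$K_{ij}=\sqrt{p_j}\,|i\rangle\langle i|+\sqrt{p_i}\,|j\rangle\langle j|,\qquad i<j .$$

Since $\sum_{i<j}K_{ij}^2=\sum_i(1-p_i)|i\rangle\langle i|\le\mathbb 1$, one further outcome completes the instrument. On that outcome the test passes.

On outcome $ij$, parties $k,\dots,N$ distinguish the states $|a_\pm\rangle=(|a_i\rangle\pm|a_j\rangle)/\sqrt2$ and fail on $a_-$. The two consecutive operations of party $k$ form a single POVM. The target always passes, because $K_{ij}|\psi_x\rangle\propto|a_+\rangle$.

The "fail" element of this discrimination has $|a_-\rangle$ as an eigenvector with eigenvalue $1$, so it is at least $|a_-\rangle\langle a_-|$. Given $x$, the total "fail" operator is therefore at least

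$$\frac12\sum_{i<j}\big(\sqrt{p_j}|a_i\rangle-\sqrt{p_i}|a_j\rangle\big)\big(\sqrt{p_j}\langle a_i|-\sqrt{p_i}\langle a_j|\big)=\frac12\Big(\sum_i|a_i\rangle\langle a_i|-|\psi_x\rangle\langle\psi_x|\Big).$$

Summing over $x$ gives $F_k\ge\frac12(\Pi_k-\Pi_{k-1})$. The sum over $k$ telescopes, as in [12], to $\sum_kF_k\ge\frac12(\mathbb 1-\Pi_0)$. Choosing $k$ uniformly proves the claim. ∎

## Appendix C: Construction of the hard states

Fix an integer $m$ with $\sqrt N\le m\le2N^{2/3}$. We first choose how the label $z\in\mathbb R^m$ biases the qubits.

**Lemma 6.** *There are absolute constants $r,C_0$ and matrices $G_1,\dots,G_N\in\{\pm1\}^{3\times m}$, at most $C_0m$ of them distinct, with the following property. For every real $m\times r$ matrix $U$ with orthonormal columns, all but at most $N/(2\cdot10^4)$ indices $i$ satisfy*

$$|U^TG_i^Ta|\ge|a|\quad\text{for all }a\in\mathbb R^3 .$$

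*Proof.* Let $\theta=1/(4\cdot10^4)$. Draw $L=C_0m$ independent uniform sign matrices $G_1,\dots,G_L$, with the integer $C_0$ fixed below.

Fix $U$ and put $P=UU^T$. Independent sign vectors $g,g'$ satisfy $\mathbb E\,g^TPg=r$, $\operatorname{Var}(g^TPg)\le2r$ and $\mathbb E(g^TPg')^2=r$. Hence $\mathbb E\|G_lPG_l^T-r\mathbb 1\|_2^2\le12r$.

By Markov's inequality, the least of the three singular values of $G_lU$ is below $2$ with probability at most $12r/(r-4)^2$. Choose $r$ so that this is at most $\theta/4$. By Hoeffding's inequality, the probability that this happens for more than $\theta L/2$ indices is at most $e^{-\theta^2L/8}$.

With probability at least $3/4$, the $3L\times m$ matrix formed by stacking the $G_l$ has squared operator norm at most $C_1L$, with $C_1$ independent of $C_0$ [16]. Put $\zeta=\sqrt{\theta/(2C_1)}$. The set of matrices $U$ has a $\zeta$-net in Frobenius norm of size at most $(1+2\sqrt r/\zeta)^{mr}$. For $C_0$ large enough, a union bound gives a choice of the $G_l$ that satisfies the norm bound and has at most $\theta L/2$ exceptional indices at every net point.

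For arbitrary $U$, let $U'$ be the nearest net point. Then

$$\sum_l\|G_l(U-U')\|_2^2\le C_1L\zeta^2=\theta L/2,$$

so at most $\theta L/2$ terms exceed $1$. Thus $G_lU$ has least singular value at least $1$ for all but $\theta L$ indices.

Finally, repeat the list cyclically to length $N$. Since $L\le N$, each entry is used at most $2N/L$ times, which leaves at most $2\theta N$ exceptions. ∎

Let $\mathcal B\subset\mathbb R^m$ be the convex body on which every coordinate of $z$, and every component of every $G_iz/\sqrt m$, has modulus at most $R$. It is an intersection of at most $(3C_0+1)m$ symmetric slabs. By Šidák's inequality [17], its standard Gaussian measure is at least the product of the measures of the slabs. For a large enough constant $R\ge1$, this is at least

$$(1-2e^{-R^2/2})^{(3C_0+1)m}\ge e^{-m/20}. \tag{S2}$$

Let $\pi$ be the standard Gaussian distribution conditioned on $\mathcal B$, and define

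$$v_i(z)=\frac{G_iz}{6R\sqrt m},\qquad \ell_h(z)=\prod_i\big(1+h_i\cdot v_i(z)\big),\qquad Z_h=\mathbb E_\pi\,\ell_h .$$

On $\mathcal B$ we have $|v_i|\le1/3$. The function $\ell_h(z)$ is the expectation of $E(h)$ in the product state with Bloch vectors $v_i(z)$. Let $\pi_h=\ell_h\pi/Z_h$ be the corresponding posterior distribution, and let $\mu_h\in\mathcal B$ be its mean.

The next lemma shows that every intermediate outcome localises $z$.

**Lemma 7.** *There is a constant $C_2$ such that, with $u=C_2m^2/N$, every intermediate $h$ and every integer $p\ge1$ satisfy*

$$\mathbb E_{\pi_h}|z-\mu_h|^{2p}\le(2u+4p)^p .$$

*Proof.* We use two standard facts about a density proportional to $e^{-\Phi}$ on a convex body, with $\nabla^2\Phi\ge A\ge\mathbb 1$ for a constant matrix $A$. Its covariance matrix is at most $A^{-1}$ [18]. Every $1$-Lipschitz function $f$ satisfies $\Pr[f\ge\mathbb Ef+t]\le e^{-t^2/2}$ [19].

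For $\pi_h$ we have $\Phi=\frac12|z|^2-\sum_i\ln(1+h_i\cdot v_i(z))$. Each $v_i$ is linear and $0<1+h_i\cdot v_i\le2$, so

$$\nabla^2\Phi\ge\mathbb 1+Q,\qquad Q=\frac1{144R^2m}\sum_iG_i^Th_ih_i^TG_i .$$

Let the columns of $U$ be eigenvectors for the $r$ smallest eigenvalues of $Q$. By Lemma 6 and $|h_i|\le1$,

$$\operatorname{tr}(U^TQU)\ge\frac{|h|^2-N/(2\cdot10^4)}{144R^2m}\ge\frac{cN}m .$$

All but at most $r$ eigenvalues of $Q$ are therefore at least $cN/(rm)$. Since $m^2\ge N$, a suitable $C_2$ gives

$$\mathbb E_{\pi_h}|z-\mu_h|^2\le\operatorname{tr}(\mathbb 1+Q)^{-1}\le r+\frac{rm^2}{cN}\le u .$$

Now apply the tail bound to $f=|z-\mu_h|$, whose mean is at most $\sqrt u$. Integrating it gives $\mathbb E(f-\sqrt u)_+^{2p}\le2^pp!\le(2p)^p$. By Minkowski's inequality, $\mathbb Ef^{2p}\le(\sqrt u+\sqrt{2p})^{2p}\le(2u+4p)^p$. ∎

We now realise this model inside a pure state, by a soft-covering argument in the spirit of [20]. Set

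$$M=\lceil e^{N/10}\rceil,\qquad\xi=e^{-N/30},\qquad\tau=10/m .$$

Given labels $z_1,\dots,z_M\in\mathcal B$ and product states $|\chi_1\rangle,\dots,|\chi_M\rangle$, write

$$w_j(h)=\langle\chi_j|E(h)|\chi_j\rangle,\qquad S_p(h)=\frac1M\sum_jw_j(h)\,|z_j-\mu_h|^{2p}.$$

**Lemma 8.** *There are labels, product states and an isometry $W:\mathbb C^M\to(\mathbb C^2)^{\otimes N}$ such that, for all intermediate $h$:*

(a) $\|W^\dagger E(h)W-\operatorname{diag}(w_j(h))\|\le\xi$;

(b) $S_p(h)\le Z_h(2u+4p)^p+\xi$ *for all integers* $1\le p\le N^{1/3}$;

(c) $M^{-2}\sum_{j,l}e^{-\tau|z_j-z_l|^2/2}\le1/10$.

*Proof.* Draw the pairs $(z_j,\chi_j)$ independently as follows. Take $z_j\sim\pi$. Then, independently for each $i$, let qubit $i$ of $\chi_j$ have Bloch vector $a\in\{\pm\hat x,\pm\hat y,\pm\hat z\}$ with probability $(1+3a\cdot v_i(z_j))/6$. Its mean Bloch vector is $v_i(z_j)$, so $\mathbb E[w_j(h)\,|\,z_j]=\ell_h(z_j)$.

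To treat all $h$ at once, define the Hilbert-space norm

$$\|T\|_*^2=\sum_P100^{-|P|}\,|\operatorname{tr}(PT)|^2,$$

where $P$ runs over Pauli strings and $|P|$ counts non-identity factors. This norm is multiplicative under tensor products. Expanding $E(h)$ in Pauli strings and applying the Cauchy–Schwarz inequality gives, whenever $|h|^2\le N/5000$,

$$|\operatorname{tr}(E(h)T)|\le\prod_i(1+100|h_i|^2)^{1/2}\,\|T\|_*\le e^{0.01N}\|T\|_* . \tag{S3}$$

Single-qubit pure states with $|\langle\alpha|\beta\rangle|^2=o$ satisfy $\||\beta\rangle\langle\alpha|\|_*^2=o+(2-o)/100$. In particular $\||\chi_j\rangle\langle\chi_j|\|_*^2=1.01^N$, and so $w_j(h)\le e^{0.015N}$.

*Part (a).* For $j\ne l$, and given the labels, corresponding qubits of $\chi_j$ and $\chi_l$ have mean squared overlap $\frac12(1+v_i(z_j)\cdot v_i(z_l))\le\frac59$. Hence

$$\mathbb E\sum_{j\ne l}\big\||\chi_l\rangle\langle\chi_j|\big\|_*\le M^2\big(\tfrac59+0.02\big)^{N/2}\le e^{-0.075N}.$$

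With probability at least $3/4$ the sum is at most four times this bound. Put $V=\sum_j|\chi_j\rangle\langle j|$. Then (S3) gives

$$\|V^\dagger E(h)V-\operatorname{diag}(w_j(h))\|\le e^{-0.06N}.$$

The case $h=0$ reads $\|V^\dagger V-\mathbb 1\|\le e^{-0.06N}$. Thus $W=V(V^\dagger V)^{-1/2}$ is an isometry. By the bound on $w_j$, the left side of (a) is $O(e^{0.015N}e^{-0.06N})\le\xi$.

*Part (b).* For a monomial $f(z)$ of degree at most $2N^{1/3}$, let $T_f$ be $M^{-1}\sum_jf(z_j)|\chi_j\rangle\langle\chi_j|$ minus its expectation. By independence,

$$\mathbb E\|T_f\|_*^2\le R^{2\deg f}\,1.01^N/M .$$

There are at most $(m+1)^{2N^{1/3}}=e^{o(N)}$ such monomials. So, with probability at least $3/4$, $\sum_f\|T_f\|_*\le e^{-0.045N+o(N)}$. By (S3), for all these $f$ and all intermediate $h$,

$$\Big|\frac1M\sum_jw_j(h)f(z_j)-Z_h\,\mathbb E_{\pi_h}f\Big|\le e^{-0.035N+o(N)} .$$

The moduli of the coefficients of the polynomial $|z-\mu_h|^{2p}$ sum to at most $[m(1+R)^2]^p=e^{o(N)}$. Linearity and Lemma 7 now give (b).

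*Part (c).* Independent standard Gaussian vectors satisfy $\mathbb E\,e^{-|z-z'|^2/4}=2^{-m/2}$. For independent $z,z'\sim\pi$, (S2) and Jensen's inequality (with $2\tau\le1$) therefore give

$$\mathbb E\,e^{-\tau|z-z'|^2/2}\le\big(e^{m/10}2^{-m/2}\big)^{2\tau}=e^2\,2^{-10}.$$

The left side of (c) has mean at most $1/M+e^22^{-10}<1/100$. So (c) holds with probability at least $9/10$.

The three failure probabilities sum to less than $1$, which completes the proof. ∎

Fix such a choice. For $s\in\mathbb R^m$ and $t\ge0$, define

$$|\psi_s\rangle=\frac1{\sqrt M}\sum_je^{\mathrm i s\cdot z_j}\,W|j\rangle,\qquad\rho_t=\mathbb E_{s\sim\mathcal N(0,\,t\tau\mathbb 1)}\,|\psi_s\rangle\langle\psi_s| .$$

The target is $|\psi\rangle=|\psi_0\rangle$, so $\rho_0=|\psi\rangle\langle\psi|$. The matrix $W^\dagger\rho_tW$ has entries $M^{-1}e^{-t\tau|z_j-z_l|^2/2}$. Hence (c) gives

$$\langle\psi|\rho_t|\psi\rangle\le\tfrac1{10}\qquad(t\ge1). \tag{S4}$$

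For any instrument from Lemma 5, (S1) implies $\sum_xq_xw_j(h_x)=1$ for each $j$, and $\sum_xq_xZ_{h_x}=1$. Together with (b), this gives

$$\sum_xq_xS_0(h_x)=1,\qquad\sum_xq_xS_p(h_x)\le2(2u+4p)^p\quad(1\le p\le N^{1/3}). \tag{S5}$$

## Appendix D: Lower bound for verification

**Theorem 2 (restated).** *For some $N$-qubit target, local verification with $\epsilon\le\frac14$ and $\delta\le\frac13$ requires $n\ge c\sqrt N\epsilon^{-1}\ln\delta^{-1}$ copies.*

*Proof.* Take $m=\lceil\sqrt N\rceil$, so that $u\le4C_2$.

*One copy.* Consider a single-copy local protocol, with outcome distribution $P_\sigma$ on input $\sigma$. Let $B(P,P')=\sum_y\sqrt{P(y)P'(y)}$. This quantity is concave in $P'$, and it does not decrease when outcomes are merged.

By Lemma 5, the protocol is a coarse-graining of a POVM $\{F_{xy}\}$ with $\sum_yF_{xy}=q_xE(h_x)$. The Cauchy–Schwarz and triangle inequalities give

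$$B(P_\psi,P_{\psi_s})\ge\sum_{x,y}|\langle\psi|F_{xy}|\psi_s\rangle|\ge\sum_xq_x\,|\langle\psi|E(h_x)|\psi_s\rangle| .$$

Apply Lemma 8(a), multiply by the phase $e^{-\mathrm is\cdot\mu_h}$ and take the real part. Since $\cos\phi\ge1-\phi^2/2$,

$$|\langle\psi|E(h)|\psi_s\rangle|\ge\frac1M\sum_jw_j(h)\Big[1-\tfrac12\big(s\cdot(z_j-\mu_h)\big)^2\Big]-\xi .$$

Averaged over $s\sim\mathcal N(0,\tau\mathbb 1)$, the right side equals $S_0(h)-\frac\tau2S_1(h)-\xi$. Concavity and (S5) yield

$$B(P_\psi,P_{\rho_1})\ge1-\gamma,\qquad\gamma=\tau(2u+4)+\xi=O(N^{-1/2}).$$

Let $\sigma=(1-2\epsilon)\rho_0+2\epsilon\rho_1$. By (S4) its fidelity is at most $1-\epsilon$. By concavity, $B:=B(P_\psi,P_\sigma)\ge1-2\epsilon\gamma$.

On the support of $P_\psi$ put $\lambda=\sqrt{P_\sigma/P_\psi}$. Since $\epsilon\le\frac14$, we have $\lambda\ge1/\sqrt2$. Under $P_\psi$, $\mathbb E(1-\lambda)=1-B$ and $\mathbb E(1-\lambda)^2\le2(1-B)$. Also,

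$$-\ln\lambda\le\lambda^{-1}-1=(1-\lambda)+(1-\lambda)^2/\lambda .$$

The relative entropy therefore obeys

$$D(P_\psi\|P_\sigma)=\mathbb E[-2\ln\lambda]\le(2+4\sqrt2)(1-B)\le16\epsilon\gamma . \tag{S6}$$

*Many copies.* For an $n$-copy protocol, let $P$ and $P'$ be the leaf distributions on $\rho_0^{\otimes n}$ and $\sigma^{\otimes n}$. Let $P^{(j)}$ be the distribution when only the $j$th copy of $\rho_0$ is replaced by $\sigma$.

The product formula of Lemma 4 gives $\ln(P/P')=\sum_j\ln(P/P^{(j)})$ on the support of $P$. By the second part of that lemma, (S6) applies to each pair $(P,P^{(j)})$. Thus

$$D(P\|P')=\sum_jD(P\|P^{(j)})\le16n\epsilon\gamma .$$

If both error probabilities are at most $\delta\le\frac13$, data processing gives

$$D(P\|P')\ge(1-2\delta)\ln\frac{1-\delta}\delta\ge\tfrac16\ln\delta^{-1}.$$

Hence $n\ge(96\gamma\epsilon)^{-1}\ln\delta^{-1}$. ∎

## Appendix E: Lower bound for tolerant verification

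We construct two mixtures of the states $\rho_t$ whose low moments in $t$ agree. Moment matching is also used in [10], for measurements without feedback within a copy. Our choice of nodes follows the dual polynomials for the OR function [21].

**Theorem 3 (restated).** *For $C/\sqrt N\le\eta<1$ and some $N$-qubit target, any $\eta$-tolerant local protocol with $\epsilon\le\frac9{10}$ requires $n\ge\epsilon^{-1}\exp[c(\eta^2N)^{1/3}]$ copies.*

*Proof.* Set

$$m=\lceil\eta^{1/3}N^{2/3}\rceil,\qquad k=\lfloor c_1(\eta^2N)^{1/3}\rfloor,\qquad J=k-1,\qquad b=8/\eta,$$

where $c_1\le\frac12$ is fixed below. Taking $C$ large ensures that $k\ge4$ and that $m$ lies in the range of Appendix C.

*The two states.* Take the $k+1$ nodes $\{0,1\}\cup\{bj^2:1\le j\le J\}$. For each node $t$, let

$$\omega_t=\prod_{t'\ne t}(t-t')^{-1},\qquad a_t=\omega_t/\omega_0 .$$

The sum $\sum_t\omega_tf(t)$ is the $k$th divided difference of $f$, so $\sum_ta_t=0$. We have $a_0=1$, $a_1<0$ and $|\omega_0|^{-1}=b^J(J!)^2$. The identity $\prod_{1\le l\le J,\,l\ne j}|j^2-l^2|=(J+j)!(J-j)!/(2j^2)$ gives

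$$|a_{bj^2}|=\frac{2(J!)^2}{(bj^2-1)(J+j)!(J-j)!}\le\frac4{bj^2}.$$

Hence the sum $A$ of the positive $a_t$ lies in $[1,1+7/b]$. Define the states

$$\rho_\pm=\frac1A\sum_{t:\,\pm a_t>0}|a_t|\,\rho_t,\qquad\sigma_\pm=\Big(1-\frac{10\epsilon}9\Big)\rho_0+\frac{10\epsilon}9\rho_\pm .$$

The fidelity of $\rho_+$ is at least $1/A\ge1-7/b$. By (S4), that of $\rho_-$ is at most $1/10$. So $\sigma_+$ has infidelity at most $\eta\epsilon$, and $\sigma_-$ has infidelity at least $\epsilon$.

*Halting the protocol.* Consider a single-copy local protocol, and write $\Delta=W^\dagger(\rho_+-\rho_-)W$. Lemma 5 and the polar decomposition of $K_xW$ give

$$\|P_{\rho_+}-P_{\rho_-}\|_1\le\sum_xq_x\|H_x\Delta H_x\|_1,\qquad H_x=\big(W^\dagger E(h_x)W\big)^{1/2}.$$

Let $\Lambda_x=\operatorname{diag}(\sqrt{w_j(h_x)})$. Positive matrices satisfy $\|\sqrt T-\sqrt{T'}\|\le\|T-T'\|^{1/2}$ [22], so Lemma 8(a) gives $\|H_x-\Lambda_x\|\le\sqrt\xi$. For any density matrix $\rho$ on $\mathbb C^M$, Hölder's inequality then gives

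$$\|H_x\rho H_x-\Lambda_x\rho\Lambda_x\|_1\le\sqrt\xi\,\big(\|H_x\sqrt\rho\|_2+\|\Lambda_x\sqrt\rho\|_2\big).$$

Since $\sum_xq_xH_x^2=\sum_xq_x\Lambda_x^2=\mathbb 1$, the $q$-average of the right side is at most $2\sqrt\xi$. Therefore

$$\|P_{\rho_+}-P_{\rho_-}\|_1\le\sum_xq_x\|\Lambda_x\Delta\Lambda_x\|_1+4\sqrt\xi . \tag{S7}$$

*Cancellation.* Fix $x$, abbreviate $w_j=w_j(h_x)$ and $S_p=S_p(h_x)$, and put $T(t)=\Lambda_xW^\dagger\rho_tW\Lambda_x$. Then

$$\Lambda_x\Delta\Lambda_x=(A\omega_0)^{-1}\sum_t\omega_tT(t).$$

By the Hermite–Genocchi formula, a $k$th divided difference is an average of $T^{(k)}(t)/k!$ over the interval spanned by the nodes. Since $b^J(J!)^2/k!\le(bk)^k$,

$$\|\Lambda_x\Delta\Lambda_x\|_1\le(bk)^k\sup_{t\ge0}\|T^{(k)}(t)\|_1 . \tag{S8}$$

The derivative $T^{(k)}(t)$ is $(-\tau/2)^k$ times the entrywise product of $e^{-t\tau|z_j-z_l|^2/2}$ with the matrix

$$\Gamma_{jl}=M^{-1}\sqrt{w_jw_l}\;|z_j-z_l|^{2k}.$$

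Multiplying entrywise by this Gaussian factor averages over conjugations by the unitaries $\operatorname{diag}(e^{\mathrm is\cdot z_j})$. It cannot increase the trace norm, so $\|T^{(k)}(t)\|_1\le(\tau/2)^k\|\Gamma\|_1$.

Put $y_j=z_j-\mu_{h_x}$ and expand

$$|z_j-z_l|^{2k}=(|y_j|^2+|y_l|^2-2y_j\cdot y_l)^k .$$

The terms have the form $|y_j|^{2\alpha}|y_l|^{2\beta}(y_j\cdot y_l)^\kappa$ with $\alpha+\beta+\kappa=k$. The moduli of their coefficients sum to $4^k$.

Each term contributes to $\Gamma$ a matrix $X^TX'$. The columns of $X$ are $\sqrt{w_j/M}\,|y_j|^{2\alpha}y_j^{\otimes\kappa}$, and $X'$ is the same with $\beta$ in place of $\alpha$. Thus

$$\|X^TX'\|_1\le\|X\|_2\|X'\|_2=\sqrt{S_{2\alpha+\kappa}\,S_{2\beta+\kappa}}\le\sqrt{S_0S_{2k}},$$

where the last step uses Hölder's inequality $S_p\le S_0^{1-p/2k}S_{2k}^{p/2k}$. It follows that

$$\|T^{(k)}(t)\|_1\le(2\tau)^k\sqrt{S_0S_{2k}}. \tag{S9}$$

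*Conclusion.* Combine (S7)–(S9), and apply the Cauchy–Schwarz inequality to the sum over $x$. As $2k\le N^{1/3}$, (S5) gives

$$\|P_{\rho_+}-P_{\rho_-}\|_1\le\sqrt2\,\big[2\tau bk(2u+8k)\big]^k+4\sqrt\xi .$$

The quantity in square brackets equals

$$320\Big(\frac{C_2km}{\eta N}+\frac{4k^2}{\eta m}\Big)\le320\,(2C_2c_1+4c_1^2),$$

which is at most $\frac12$ for small enough $c_1$. Also $4\sqrt\xi\le2^{-k-1}$ for large $N$. So $P_{\rho_+}$ and $P_{\rho_-}$ are within total variation distance $2^{-k}$, and $P_{\sigma_+}$ and $P_{\sigma_-}$ are within $\frac{10}9\epsilon\,2^{-k}$.

In an $n$-copy protocol, change the copies from $\sigma_+$ to $\sigma_-$ one at a time. By Lemma 4, each change moves the acceptance probability by at most $\frac{10}9\epsilon\,2^{-k}$. An $\eta$-tolerant protocol must move it by at least $\frac13$ in total. Hence

$$n\ge\tfrac3{10}\,\epsilon^{-1}2^k\ge\epsilon^{-1}2^{k/2}.$$

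Since $k\ge\frac12c_1(\eta^2N)^{1/3}$, this is the claimed bound. ∎
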